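\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\rf}{ref}

\title{Branch-and-cut proof complexity of CSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A negative instance of a constraint satisfaction problem is an infeasible $0$--$1$ program. Stabbing Planes is the proof system that models the refutation of such programs by branch and cut. We determine the finite idempotent algebras for which it is efficient. All finite constraint languages invariant under an algebra have Stabbing Planes refutations of polynomial length if and only if the algebra has bounded width, that is, if and only if Resolution already suffices. The result is unconditional and the coefficients are unrestricted.

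The main step is a lower bound $\exp(\Omega(\log^{6/5}n))$ for linear equations modulo any prime, with three variables per equation. In particular, the quasi-polynomial Stabbing Planes refutations of Tseitin formulas cannot be made polynomial.
\end{abstract}

\section{Introduction}

For a finite relational structure $\mathcal A$, the constraint satisfaction problem CSP($\mathcal A$) asks whether a given structure $\mathcal X$ admits a homomorphism to $\mathcal A$. Each such problem is in P or is NP-complete \cite{Bul,Zhuk}. A negative answer means that a small set of clauses $HOM(\mathcal X,\mathcal A)$ is unsatisfiable, and a refutation of these clauses certifies it. For a given proof system, one wants to know which problems have short refutations of all negative instances.

For strong systems this question was taken up by Gaysin \cite{G1}, who proved the soundness of Zhuk's algorithm in the theory $V^1$ with three additional axiom schemes. She later obtained short proofs in the quantified calculus $G$ for all problems that this algorithm solves \cite{G2}, and in Extended Frege for Mal'tsev problems \cite{G3}. For Resolution, bounded-depth Frege, Sums-of-Squares and several other systems, Atserias and Ochremiak \cite{AO} showed that short refutations exist exactly for the problems of bounded width. In each of these systems the obstacle is linear equations over a finite abelian group.

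That classification leaves out the proof systems of integer programming, which handle linear equations unexpectedly well. Beame et al.\ \cite{SP} introduced Stabbing Planes as a model of branch and cut and showed that it simulates Cutting Planes \cite{CCT}. They also gave refutations of length $n^{O(\log n)}$ for Tseitin formulas, the standard hard systems of equations modulo $2$. The same bound was then obtained in Cutting Planes \cite{DT} and extended to all finite fields \cite{Fle}. Polynomial length was not excluded. The exponential-type lower bounds for the two systems \cite{Pud,GP} use monotone interpolation, which gives nothing for Tseitin formulas (see \cite{SP}). The geometric methods of \cite{Dan} give only polynomial lower bounds on length and logarithmic lower bounds on depth.

Our main result (Theorem \ref{main}) is that the boundary for Stabbing Planes is again bounded width. If a finite idempotent algebra does not have bounded width, then it preserves two ternary relations for which explicit negative instances require length $\exp(\Omega(\log^{6/5}n))$. For Tseitin formulas on cubic graphs this gives a superpolynomial lower bound on Stabbing Planes length, and hence a superlogarithmic lower bound on depth.

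The proof does not use interpolation. It regards a refutation as a partition of space into convex cells. We show that many points must lie in corners of their cells, and then that no partition into few convex cells has so many points in corners. Tracking fractional points through a refutation goes back to rank lower bounds \cite{BGH}; its combination with short cycles and anticoncentration appears in \cite{Dan}. We also borrow the Fourier method of Esseen and Hal\'asz \cite{Hal}, dissociated sets \cite{TV}, and the comparison of noise with erasures \cite{Sam}. The second half of the proof is related to Littlewood--Offord theorems for polytopes \cite{OST} and for sets in convex position \cite{FKS}, but it must work inside cells of superpolynomially small measure.

Section \ref{prelim} contains the background. Section \ref{linear} describes the hard instances, and Section \ref{outline} reduces the lower bound to two statements about corners. These are proved in Section \ref{lower}, which ends with the main theorem.

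\section{Preliminaries}\label{prelim}

\subsection{CSP and universal algebra}

An instance of CSP($\mathcal A$) consists of variables and constraints. A constraint applies a relation of $\mathcal A$ to a tuple of variables. The clauses $HOM(\mathcal X,\mathcal A)$ have an atom $x_{e,a}$ for each variable $e$ and value $a$. As inequalities they read
\[
\sum_a x_{e,a}\ge1,\qquad x_{e,a}+x_{e,a'}\le1\quad(a\ne a'),\qquad \sum_{i=1}^r x_{e_i,a_i}\le r-1,
\]
the last for every constraint on $(e_1,\dots,e_r)$ and every tuple $(a_1,\dots,a_r)$ that it forbids. They define the \emph{polytope} $P\subseteq[0,1]^n$ of the instance.

A constraint language has \emph{bounded width} if a fixed level of local consistency detects all its negative instances. Such instances have Resolution refutations of polynomial length \cite{AO}. An algebra is \emph{idempotent} if its operations satisfy $f(x,\dots,x)=x$. It has bounded width if every finite set of relations invariant under its operations does.

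\begin{theorem}[\cite{BK,Val,Sze}]\label{algebra}
If a finite idempotent algebra does not have bounded width, then some subalgebra has a homomorphic image that carries a nontrivial abelian group structure for which all operations are group homomorphisms.
\end{theorem}

Indeed, by \cite{BK} the generated variety admits the unary or the affine type. By \cite{Val,Sze}, some quotient of a subalgebra is then a two-element algebra of projections or a nontrivial affine algebra.

\subsection{Stabbing Planes}

\begin{definition}[\cite{SP}]
A \emph{Stabbing Planes refutation} of $P$ is a binary tree. The two edges below each inner node are labelled $a\cdot x\le t$ and $a\cdot x\ge t+1$, with $a\in\Z^n$ and $t\in\Z$. For every leaf, no point of $P$ satisfies all inequalities on its branch. The \emph{length} is the number of nodes.
\end{definition}

Fix a prime $p$. Implied constants may depend on $p$, and $n$ is always large. A \emph{grid point} is a point of $\{0,\frac1p,\dots,1\}^n$.

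\begin{definition}
A \emph{rounding tree} for $P$ is a decision tree with queries $b\cdot x<t$, where $b\in\Z^n$, $|b|_\infty\le2^{n^2}$, and no grid point satisfies $b\cdot x=t$. Each leaf has a label $a\in\Z^n$ such that $a\cdot x\notin\Z$ for every grid point $x\in P$ reaching it.
\end{definition}

The points of $\R^n$ that reach a given leaf form a convex set, its \emph{cell}.

\begin{lemma}\label{tree}
A refutation of length $s$ yields a rounding tree with $O(s)$ nodes.
\end{lemma}
\begin{proof}
Replace each branching by the queries $a\cdot x<t+\frac1{2p}$ and $a\cdot x<t+1-\frac1{2p}$. Make the middle outcome a leaf with label $a$. No grid point of $P$ reaches an original leaf.

For each query, require $b\cdot x\le t-1$ for the grid points on one side and $b\cdot x\ge t+1$ for those on the other. This is a feasible linear system in $(b,t)$, with coefficients of bounded bit size. Cramer's rule gives an integer solution within the required bound.
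\end{proof}

\subsection{Auxiliary lemmas}

\begin{lemma}\label{volume}
\emph{(a)} A finite set of vectors of rank $r$ contains $r$ vectors of which every member is a combination with coefficients in $[-1,1]$.

\emph{(b)} For $\varepsilon>0$, every real matrix has a possibly empty nonsingular square submatrix $A$ with the following properties. The entries of $A^{-1}$ have absolute value at most $1/\varepsilon$. Every row is within $\varepsilon$, in the maximum norm, of a combination of the rows meeting $A$ with coefficients in $[-1,1]$.
\end{lemma}
\begin{proof}
For (a), take a basis of maximal volume and use Cramer's rule. For (b), maximize $|\det A|\varepsilon^{-r}$ over all $r\ge0$ and all $r\times r$ submatrices. Deleting a row and a column bounds the inverse. Exchanging a row bounds the coefficients that express it on the columns of $A$. Adding a row and a column bounds the error.
\end{proof}

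The \emph{weight} of an integer combination is the sum of the absolute values of its coefficients. For a random vector $X$ put $Q(X)=\sup_v\Pr[|X-v|_\infty\le1]$. Vectors $v_1,\dots,v_r\in\R^r$ are \emph{$(\varepsilon,\eta)$-triangular} if, in some orthonormal basis, $|v_{ii}|\ge\varepsilon$ and $|v_{il}|\le\eta$ for $l<i$.

\begin{lemma}\label{fourier}
Let $X\in\R^r$ have a nonnegative characteristic function. Suppose that, with probability at least $1/2$, a list of $g$ independent copies of $X$ has integer combinations of weight at most $h$ that form an $(\varepsilon,\eta)$-triangular system. If $\varepsilon\le1$ and $\eta\ge2h\sqrt{g\lambda^3/s}$, then the sum $X'$ of $s$ independent copies satisfies
\[
Q(X')\le (Cr^2\eta/\varepsilon)^r+C^re^{-\lambda^3}
\]
for an absolute constant $C$.
\end{lemma}
\begin{proof}
Write $\|\cdot\|$ for the distance to $\Z$, and let $\phi(\theta)=\E\cos(2\pi\theta\cdot X)$. Then $\phi(\theta)\le1-\E\|\theta\cdot X\|^2$. Esseen's inequality with a product kernel gives $Q(X')\le C_1^r\int_{[-1,1]^r}\phi^s$. So it suffices to bound the volume of
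\[
T=\{\theta\in[-1,1]^r:\E\|\theta\cdot X\|^2\le\lambda^3/s\}.
\]
For $\theta\in T$, Markov's inequality shows that, with probability at least $3/4$, all combinations $v$ of weight at most $h$ have $\|\theta\cdot v\|\le\eta$. By averaging, some triangular system has $\|\theta\cdot v_i\|\le\eta$ for all $i$ on a quarter of $T$.

In the basis of that system, such a $\theta$ has $|\theta_i|\le\sqrt r$ and $\|\sum_{l\ge i}\theta_lv_{il}\|\le(r+1)\eta$. Given $\theta_{i+1},\dots,\theta_r$, this confines $\theta_i$ to a set of measure $O(r^2\eta/\varepsilon)$.
\end{proof}

\section{The linear case: hard instances}\label{linear}

Let $\lambda$ be a large integer and $N=2^\lambda$. Logarithms are binary.

\subsection{The equations and their local moves}

The graph $G$ has vertices $(q,i)$ with $q\in\Z_N^{301}$ and $i\in\Z_{602}$. For each $q$, the edges $(q,i)(q,i+1)$ form a \emph{ring}. For $0\le i\le300$, we join $(q,i)$ to $(q',i+301)$, where $q'$ is $q$ with coordinate $i$ increased by one. Thus $G$ is a torus with its vertices replaced by rings. It is cubic, and bipartite by the parity of $i$. Let $E$ be its edge set and fix an even vertex as the root.

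The instance has a variable $\varphi_f\in\Z_p$ for each $f\in E$, and the equations
\begin{equation}\label{system}
\sum_{f\ni v}\varphi_f=\begin{cases}1&\text{if $v$ is the root,}\\0&\text{otherwise.}\end{cases}
\end{equation}
Summing over each side of $G$ shows that there is no solution. From now on $P$ is the polytope of this instance, so $n=p|E|=\Theta(N^{301})$.

We regard assignments as $\Z_p$-flows, with edges directed from even to odd vertices. A flow has \emph{defect} $v$ if it is a unit flow along a path from the root to $v$, plus a circulation. It then satisfies every equation except the one at $v$. Write $\chi(\varphi)\in\{0,1\}^n$ for the indicator vector of a flow.

Every edge $f$ lies on two cycles $C_f,C'_f$ of bounded length that share no other edge. For an edge of a ring, take the ring and a cycle around a square of the torus. For an edge between rings, take two squares, using opposite arcs in the two common rings. Direct both cycles along $f$.

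A \emph{type} is a pair $(f,a)\in E\times\Z_p$. Its \emph{offset} and its \emph{move} are
\[
o_{f,a}=\chi(aC'_f)-\chi(0),\qquad w_{f,a}=\chi(aC'_f+C_f)-\chi(aC'_f).
\]
A \emph{random move} is the move of a uniformly random type. A \emph{block} consists of a uniformly random type and a uniformly random bit $\xi$, and its value is $o+\xi w$. Let $W_s$ be the sum of $s$ independent vectors $(\xi'-\xi)w$, with $w$ a random move and $\xi,\xi'$ independent bits. It is symmetric and has a nonnegative characteristic function.

Let $L$ be the lattice of integer vectors $(v_a)_{a\in\Z_p}$ with sum zero. Let $L_0\subset L$ be defined by $\sum_a av_a\equiv0\pmod p$, so that $pL\subseteq L_0$. The second differences $e_{a+2}-2e_{a+1}+e_a$ generate $L_0$: modulo them, the $p$ generators $e_{a+1}-e_a$ of $L$ are equal and sum to zero. Now $w_{f,a+1}-w_{f,a}$ is exactly such a second difference on the coordinates of $f$. Hence
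\begin{equation}\label{moves}
\parbox{0.82\textwidth}{a vector $v\in L_0$, placed on the coordinates of $f$, is an integer combination of the moves of $f$ of weight $O(|v|_\infty)$.}
\end{equation}

\subsection{Pseudo-solutions}

Let $M=3\lceil2^{\lambda^{0.41}}\rceil$. Take a cubic expander with $M^2$ edges \cite{Bol}, subdivide each edge, and attach a pendant vertex to each new vertex. Call the result $H_0$. Join the pendant vertices into $M$ disjoint cycles $\Gamma_1,\dots,\Gamma_M$ of length $M$. This gives a cubic graph $H$. Orient its edges and choose a vertex $v_j$ on each $\Gamma_j$. Deleting $k\le M$ edges from $H_0$ or from $H$ leaves a \emph{large component} that misses only $O(k)$ vertices.

\begin{lemma}\label{embed}
There are random paths $P_e$ in $G$, for $e\in E(H)$, which form a subdivision of $H$ with probability $1-o(1)$. Each has length $O(N)$ and contains a given edge with probability $O(N/|E|)$. The paths of any matching are independent.
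\end{lemma}
\begin{proof}
Colour the edges of $H$ properly by $1,\dots,5$. Give each vertex $v$ an independent uniform point $q_v$ of the torus. Route an edge $vv'$ of colour $c$ from $q_v$ to $q_{v'}$ by increasing one coordinate at a time until it is correct, in the cyclic order $10c,10c+1,\dots$. If $q_v$ and $q_{v'}$ agree in a coordinate, let the path be empty.

With probability $1-o(1)$, any two of the points $q_v$ differ in all coordinates. A point of a route takes all coordinates but one from the two ends. So a route avoids the other points $q_v$, and routes of disjoint edges are disjoint. A common point of two routes with common end $v$ differs from $q_v$ in at most two coordinates. Their indices are within $2$ of both $10c$ and $10c'$, where $c\ne c'$ are the colours. Hence the point is $q_v$.

Lift the routes to $G$ by arcs of rings. In the ring of $q_v$, join the three entry points to the middle one. The construction is invariant under translations, which gives the probability bound.
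\end{proof}

Let $\varphi^*$ be a unit flow along a shortest path from the root to the image of $v_1$. For $z\in\Z_p^{E(H)}$ we have
\[
\chi\Big(\varphi^*+\sum_e z_eP_e\Big)=\iota(\chi(z))
\]
for an affine map $\iota$. Its linear part $\iota'$ copies the coordinates of $e$ to each edge of $P_e$, up to a permutation $a\mapsto\pm a+c$. Such permutations preserve $L_0$. Defects in $H$ are defined with $v_1$ as the root, so they correspond to defects in $G$.

A \emph{pseudo-solution} is obtained from $\chi(z)$, where $z$ has defect $v_j$, by \emph{averaging} $\Gamma_j$ and possibly other cycles $\Gamma_i$. This means setting all coordinates of their edges to $1/p$. If $I$ indexes these cycles, the result is the mean of
\begin{equation}\label{mean}
\chi\Big(z+c\sum_{i\in I}\Gamma_i\Big),\qquad c\in\Z_p.
\end{equation}
Changing $z$ along an arc of $\Gamma_j$ does not change this mean. So in (\ref{mean}) the defect can be placed at any vertex of $\Gamma_j$.

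Take $N^{16}$ \emph{window blocks} and $N^{104}$ \emph{outer blocks}, all independent, and consider the points
\begin{equation}\label{point}
x=\iota(y)+\sum_i(o_i+\xi_iw_i).
\end{equation}
With probability $1-o(1)$ the paths form a subdivision, and the cycles of different blocks avoid each other, the paths and $\varphi^*$. In that case, if $y$ is a pseudo-solution, then $x$ is a grid point of $P$. Indeed, for each equation, $x$ is a mean of assignments that satisfy it.

\section{Outline of the argument}\label{outline}

Put
\[
S=2^{\lambda^{1.2}},\qquad \kappa=\lceil30\lambda^{0.2}\rceil,\qquad\gamma=2^{-\lambda^{0.42}},
\]
and suppose that $P$ has a rounding tree with at most $S$ nodes. Since coefficients may be huge, we measure each query against the moves that leave the earlier queries nearly unchanged.

\begin{definition}[Scales]
Let $\Theta$ be a sequence of at most $\kappa$ inner nodes, repetitions allowed, with queries $(b_i,t_i)$. Its \emph{scales} $\sigma_i\ge0$ are defined recursively. For a list $F$ of moves, let $V_i(F)$ be the maximum of $|b_i\cdot v|$ over integer combinations $v$ of $F$ of weight at most $N^{20}$ that satisfy $|b_l\cdot v|\le\sigma_l/N$ for all $l<i$. Then $\sigma_i$ is the least number such that
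\[
\Pr[V_i(F)>\sigma_i]\le1/(2\kappa)
\]
for a list $F$ of $N^{40}$ random moves. A vector $v$ is \emph{negligible} for $\Theta$ if $|b_i\cdot v|\le\sigma_i/N^{30}$ for all $i$.
\end{definition}

\begin{definition}[Corners]
A \emph{flag} of a leaf is a sequence of $\kappa$ inner nodes on its branch whose scales are all positive. A point $x\in\R^n$ is a \emph{corner} if its leaf has a flag with
\begin{equation}\label{corner}
\sum_{i\le\kappa}|b_i\cdot x-t_i|/\sigma_i\le2\kappa.
\end{equation}
\end{definition}

Let $X_{\rm out}$ be the sum of the values of the outer blocks. Under our supposition we prove two contradictory statements.

\begin{theorem}\label{many}
For some $x_0\in\R^n$, the point $x_0+X_{\rm out}$ is a corner with probability at least $\gamma$.
\end{theorem}

\begin{theorem}\label{few}
For every $x_0\in\R^n$, this probability is less than $\gamma$.
\end{theorem}

For Theorem \ref{many} we lead a family of pseudo-solutions down the tree. A query that threatens to split the family is either settled by reading a few variables or becomes a term of a flag. A flag reveals few linear relations modulo $p$, too few to locate the defect. So the family cannot reach a leaf before a whole flag has been collected.

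Theorem \ref{few} does not use the leaf labels. If corners were frequent, their averages would occupy a noticeable part of a finer lattice while staying close to the boundaries of the cells. We then find many almost disjoint translates of these averages inside one cell, more than it has room for.

\section{The lower bound for Stabbing Planes}\label{lower}

\subsection{Properties of scales}

\begin{lemma}\label{spread}
For every flag and $s\ge N^{100}$ we have $Q\big((b_i\cdot W_s/\sigma_i)_{i\le\kappa}\big)\le N^{-\kappa/2}$.
\end{lemma}
\begin{proof}
By minimality of $\sigma_i$, a list of $N^{40}$ random moves has $V_i\ge\sigma_i$ with probability above $1/(2\kappa)$. With high probability, $N^{41}$ copies of $W_1$ contain, up to sign, such a list for every $i$. The images of the maximizing combinations are $(1,1/N)$-triangular. Apply Lemma \ref{fourier} with $g=N^{41}$, $h=N^{20}$ and $\eta=1/N$.
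\end{proof}

A \emph{replica} of a move $w$ in a list $F$ is a signed sum of at most $80\kappa$ distinct members of $F$ that differs from $w$ by a negligible vector. Split the window blocks into $N^{11}$ \emph{groups} of size $N^5$. The \emph{window variables} are the window blocks and the edges of $H$. The moves of an edge $e$ of $H$ are all moves of the edges of $P_e$.

\begin{lemma}\label{good}
There is $u=O(\lambda^{0.4})$ such that the following holds with probability $1-o(1)$. For every $\Theta$ there is a set $U(\Theta)$ of at most $u$ window variables with these properties, where moves of the remaining window variables are called good.

\emph{(a)} If $v$ is a combination of good moves of weight at most $N^{18}$, and $|b_l\cdot v|\le\sigma_l/N^2$ for all $l<i$, then $|b_i\cdot v|\le2\sigma_i$.

\emph{(b)} Every move of an edge of $H$ outside $U(\Theta)$ has replicas in at least $N^{11}/8$ groups.
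\end{lemma}
\begin{proof}
Fix $\Theta$ and let $F$ be a list of $g\in\{N^5,N^{40}\}$ random moves. With probability at least $1/2$ it is \emph{tame}, meaning that $V_i(F)\le\sigma_i$ for all $i$.

For tame $F$, the sums of $40\kappa$ members fall into at most $N^{30\kappa}$ classes with negligible differences. To see this, treat $b_1,b_2,\dots$ in turn. On each current class, $b_i$ varies by at most $\sigma_i$, and we cut its range into $N^{30}$ intervals. Call a member \emph{new} if it has no replica among its predecessors. There are fewer than $N$ new members. Otherwise, since $\binom N{40\kappa}>N^{30\kappa}$, two sets of new members would lie in one class, and the last member of their symmetric difference would not be new.

Call $F$ \emph{rich} if a random move lacks a replica in $F$ with probability at most $4N/g$. If $F$ is not rich, each member was new with conditional probability above $4N/g$. By the Chernoff bound, $F$ is tame and not rich with probability $e^{-\Omega(N)}$. So it is tame and rich with probability at least $1/3$.

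Fix in advance a tame rich list $F^*$ of length $N^{40}$. Except with probability $e^{-\Omega(N^{11})}$, a quarter of the groups are rich. Then all but an $8N^{-4}$ fraction of types have replicas in $N^{11}/8$ groups. Put into $U(\Theta)$ the window variables having a move without a replica in $F^*$, and the edges of $H$ that violate (b). For (a), replace every move by its replica in $F^*$. The weight stays below $N^{20}$ and each $b_l\cdot v$ changes by at most $\sigma_l/N^{12}$, so tameness applies.

A window block enters $U(\Theta)$ with probability $O(N^{-39})$, independently of the others. Given the groups, an edge of $H$ enters with probability $O(N^{-3})$, independently along a matching. Any $k$ edges contain a matching of size $k/5$. Hence $|U(\Theta)|>u$ has probability $N^{-\Omega(u)}$. There are $2^{O(\lambda^{1.4})}$ sequences $\Theta$, and a union bound finishes the proof.
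\end{proof}

\subsection{Corners are frequent}

Fix the paths, all types and the outer bits, so that Lemma \ref{good} and the disjointness stated after (\ref{point}) hold. A \emph{window point} is a pair $(y,\xi)$, where $\xi$ gives the window bits. It is \emph{Boolean} if $y=\chi(z)$ for some $z\in\Z_p^{E(H)}$, and \emph{fractional} if $y$ is a pseudo-solution. We consider no other $y$, and we identify the pair with the grid point (\ref{point}).

A partial assignment $\rho$ to the window variables is \emph{allowed} if its part on $H$ extends to a flow with defect in the large component of $H-\dom\rho$. A defect can be moved along any path avoiding $\dom\rho$. So a uniform flow with defect $v$ in that component extends $\rho$ with a probability $\pi(\rho)$ that does not depend on $v$. When the edges are revealed in stages, each stage is uniform among the allowed extensions.

\subsubsection{Descending the tree}

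We describe a procedure that inspects an unknown window point. It maintains a node, an allowed $\rho$, a sequence $\Theta$, and a number $a_i$ for each term of $\Theta$. It starts at the root with $\rho$ and $\Theta$ empty. A window point $x$ is \emph{compatible} if it extends $\rho$ and $|b_i\cdot x-a_i|\le\sigma_i/N^4$ for all $i$.

Suppose the current query is $(b,t)$. Changing signs if necessary, let $b\cdot x<t$ lead to the smaller subtree. Let $\Theta'$ be $\Theta$ followed by the current node, let $\sigma$ be its last scale, and put $U=U(\Theta')\setminus\dom\rho$. An allowed extension of $\rho$ to $U$ is \emph{critical} if no Boolean compatible point extends it, or if some Boolean compatible point extending it has $b\cdot x\le t+\sigma$.

If there is no critical extension, the procedure moves to the larger subtree. Otherwise it performs a \emph{round}: it reads the variables of $U$ and adds them to $\rho$. There are then two cases.
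\begin{itemize}
\item Some compatible point has $|b\cdot x-t|\le\sigma$. Then $\sigma>0$. The procedure stays at the node and replaces $\Theta$ by $\Theta'$. It records a \emph{noisy value} $a\in t+\sigma N^{-5}\Z$, drawn with probability proportional to $\exp(-N^5|a-b\cdot x|/\sigma)$, where $x$ is the input.
\item No compatible point is that close. Then all compatible points lie on one side, by (\ref{close}) below, and the procedure moves to that side.
\end{itemize}
It \emph{stops} at a leaf, or when $\Theta$ has $\kappa$ terms. It \emph{aborts} if it reads an averaged edge, if $\rho$ is no longer allowed, if no compatible point remains, if $|a-t|>3\sigma$, or if it needs more than $r_0=p^u\lambda^2$ rounds. Thus $|\dom\rho|\le ur_0=2^{O(\lambda^{0.4})}$, which is $o(M)$. The number of possible transcripts without an abort, partial ones included, is $\exp(N^{o(1)})$.

\begin{lemma}\label{follow}
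Every compatible fractional point reaches the current node. If $\Theta$ has $\kappa$ terms, every such point is a corner.
\end{lemma}
\begin{proof}
Let $x$ be compatible. Let $x'$ be compatible, or a mean of $p$ Boolean compatible points, and suppose that $x,x'$ agree on $U$. By (\ref{moves}), $p^2(x-x')$ is a combination of good moves for $\Theta'$ of weight $O(N^{16})$. Lemma \ref{good}(a) gives
\begin{equation}\label{close}
|b\cdot x-b\cdot x'|\le\sigma/2.
\end{equation}
This justifies the move after a round. It also shows that all compatible points satisfy $|b_i\cdot x-t_i|\le2\sigma_i$ for every term of $\Theta$.

It remains to consider a node without critical extensions. Let $x$ be compatible and fractional. Its cycle $\Gamma_j$ has $M$ vertices, so it meets the large component of $H-(\dom\rho\cup U)$. Place the defect there in (\ref{mean}). This writes $x$ on $U$ as a mean of $p$ allowed extensions of $\rho$. Each extends to a Boolean compatible point on which $b$ exceeds $t+\sigma$. By (\ref{close}), $b\cdot x>t$.
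\end{proof}

\subsubsection{What a transcript reveals}

For a transcript $\tau$, let $\Lambda_\tau(y)$ be the probability that uniform window bits $\xi$ extend $\rho$ and that $(y,\xi)$ produces the recorded noisy values. If $y$ extends $\rho$, this is the probability of obtaining $\tau$ on input $(y,\xi)$.

\begin{lemma}\label{signature}
For each $\Theta$ there is a homomorphism $\sig$ from $(\frac1pL)^{E(H)}$ to a group of order at most $g_0=2^{O(\lambda^{0.4})}$ that vanishes on $L_0^{E(H)}$ and has the following property. If $\tau$ has sequence $\Theta$ and $\sig(y'-y)=0$, then
\[
\Lambda_\tau(y')\ge\Lambda_\tau(y)/2-e^{-N}.
\]
\end{lemma}
\begin{proof}
Let $E'=E(H)\setminus U(\Theta)$ and $\mathcal L=L^{E'}$, with the basis given by a fixed basis of $L$. Take any $40\kappa$ basis vectors and their $N^{40\kappa}$ combinations $c$ with coefficients in $[0,N)$. By (\ref{moves}) and Lemma \ref{good}(a), the vectors $p\iota'(c)$ fall into at most $(2N^{30})^\kappa$ classes with negligible differences. Subtract two in one class and divide by a power of $p$. We get $c\in\mathcal L\setminus p\mathcal L$, supported on the chosen basis vectors, with entries $O(N)$ and with $\iota'(c)$ negligible.

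Such vectors therefore span a subspace of codimension below $40\kappa$ in $\mathcal L/p\mathcal L$. Choose $c^1,c^2,\dots$ among them forming a basis of this subspace. Let $\sig$ be the quotient map by the subgroup generated by $L_0^{E(H)}$ and all $c^i/p$. The quotient has order at most $p^{80\kappa+pu}$.

Let $\sig(y'-y)=0$. Two probability vectors that differ by an element of $L_0$ are equal, so $y'=y$ outside $E'$. Thus $y'-y=\sum_i k_ic^i/p+v$, with $0\le k_i<p^2$ and with $v\in L_0^{E'}$ having entries at most $N^{1+o(1)}$. So $\iota'(y'-y)$ is a sum of $N^{o(1)}$ negligible vectors and at most $N^3$ signed moves of edges in $E'$.

Define $\Lambda_\tau$ in the same way for arbitrary translates of (\ref{point}). A negligible translation changes it by a factor $1\pm O(\kappa N^{-25})$. It now suffices to show that translating by one signed move $w$ loses at most a factor $1+N^{-4}$ and an additive $\exp(-N^{1.1})$.

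We may assume $w$ is not negligible. It has $\Omega(N^{11})$ disjoint replicas avoiding $\dom\rho$. Call a replica \emph{on} if its positive members have bit $1$ and its negative members bit $0$, and \emph{off} if the opposite holds. The two states have equal probability, at least $2^{-80\kappa}$. Except with probability $\exp(-N^{1.1})$, at least $N^{10.5}$ replicas are on, and the numbers of on and off replicas have ratio $1\pm O(N^{-4.5})$. On this event, switch a uniformly chosen on replica to off. The resulting measure on bits has density at most $1+O(N^{-4.5})$, and the switch cancels $w$ up to a negligible vector. This proves the claim.
\end{proof}

\subsubsection{The defect stays hidden}

Run the procedure on $(\chi(z),\xi)$, where $j\le M$ is uniform, $z$ is a uniform flow with defect $v_j$, and $\xi$ is uniform. Write $\Pr_j$ for probabilities given $j$. A cycle is \emph{untouched} if it has no edge in $\dom\rho$. It then lies in the large component.

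Suppose that the procedure stops. Let $a$ be the label of the leaf reached, or $a=0$ if it stopped at an inner node. Let $\delta_i$ be the change in $\chi(z)$ caused by averaging $\Gamma_i$. The \emph{colour} of $\Gamma_i$ is the pair
\[
\big(\sig(\delta_i),\ a\cdot\iota'(\delta_i)\bmod1\big).
\]
Colours lie in a group of order at most $pg_0$ and exponent dividing $p^2$. An untouched cycle is \emph{lonely} if fewer than $p^2$ untouched cycles have its colour.

\begin{lemma}\label{hidden}
With probability $1-o(1)$, the procedure stops and $\Gamma_j$ is untouched and not lonely.
\end{lemma}
\begin{proof}
We compare with a reference experiment that has no defect. Its bits $\xi$ are uniform, and its noisy values come from $(\chi(z'),\xi)$ for a uniform $z'\in\Z_p^{E(H)}$. The edges that are read receive uniform allowed values, independently of $z'$. This experiment produces $\tau$ with probability $\rf(\tau)=\pi(\rho)\E_{z'}\Lambda_\tau(\chi(z'))$.

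The map $z\mapsto\sig(\chi(z)-\chi(0))$ is a homomorphism, so each of its nonempty fibres has density at least $1/g_0$. By Lemma \ref{signature}, for any transcript that leaves $\Gamma_j$ untouched and any set $\mathcal Z$ of flows,
\begin{equation}\label{compare}
\Pr\nolimits_j[\tau,\ z\in\mathcal Z]\le\big(2g_0\rf(\tau)+2e^{-N}\big)\Pr\nolimits_j[z\in\mathcal Z\mid z\text{ extends }\rho].
\end{equation}

\emph{Touching.} The transcripts just before a given round are mutually exclusive, and the set read next meets at most $u$ cycles. Sum (\ref{compare}) over transcripts and rounds, and average over $j$. The probability that $\Gamma_j$ is ever touched is $O(r_0ug_0/M)=o(1)$.

\emph{Aborting.} The input stays compatible except with probability $O(\kappa e^{-N})$. So the only remaining cause of an abort is the number of rounds. Fix $j$ and a list of integers coding the noisy values. There are $2^{O(\lambda^{1.2})}$ such lists. Feed the list to the procedure in place of the true noisy values. In each round that leaves $\Gamma_j$ untouched, a designated critical extension is read with conditional probability at least $p^{-u}$. Hence $r_0$ such rounds with fewer than $\lambda^2/2$ critical outcomes have probability at most $e^{-\lambda^2/8}$.

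In a true run with a compatible input, each critical outcome either extends $\Theta$ or leads to the smaller subtree. This happens at most $\kappa+\log S<\lambda^2/2$ times. A union bound over the lists shows that aborting has probability $o(1)$.

\emph{Loneliness.} Fix a final transcript. The colours depend only on the values of $z$ on the cycles, and at most $p^3g_0$ cycles are lonely. Given that $z$ extends $\rho$, these values have the same law for all $v_j$ in the large component of $H_0-\dom\rho$. Only $O(ur_0)$ indices $j$ are excluded. By (\ref{compare}), $\Gamma_j$ is lonely with probability $O(g_0(g_0+ur_0)/M)=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
With probability $1-o(1)$, Lemma \ref{hidden} applies and the final transcript has $\Lambda_\tau(\chi(z))\ge e^{-N/3}$. Average $\Gamma_j$ and $p^2-1$ other untouched cycles of its colour. The resulting pseudo-solution $y$ extends $\rho$, and $\sig(y-\chi(z))=0$. By Lemma \ref{signature},
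\begin{equation}\label{third}
\Lambda_\tau(y)\ge\Lambda_\tau(\chi(z))/3.
\end{equation}
Incompatible points contribute only $O(e^{-N})$ to $\Lambda_\tau(y)$, so some $x=(y,\xi')$ is compatible. The choice of colours gives $a\cdot x\in\Z$, and $x$ is a grid point of $P$. By Lemma \ref{follow}, the procedure cannot have stopped at a leaf. So $\Theta$ has $\kappa$ terms.

Now choose $j,z$ as before, average $\Gamma_j$ and $p^2-1$ independent uniformly random cycles, and run the procedure on the resulting fractional point. Summing (\ref{third}) over transcripts, it collects $\kappa$ terms with a compatible input with probability at least $M^{-p^2}$. The input is then a corner.

This holds for a $1-o(1)$ fraction of the data fixed at the start of the subsection. Since $M^{-p^2}\ge2\gamma$, averaging lets us fix everything except the outer blocks.
\end{proof}

\subsection{Corners are rare}

Assume that $x=x_0+X_{\rm out}$ is a corner with probability at least $\gamma$. Order the flags of each leaf. A \emph{piece} is the set of corners with a given leaf and a given first flag satisfying (\ref{corner}). The left side of (\ref{corner}) is affine on the cell. So the pieces are disjoint convex sets, and there are at most $S^{\kappa+1}$ of them. Put
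\[
\ell=\lceil\lambda^{0.45}\rceil,\quad Z=2^{\lceil\sqrt\lambda\rceil},\quad m=\lambda^{20},\quad d=m\ell,\quad\Delta=\lambda^{0.41}.
\]

\subsubsection{Passing to a small cube}

For a set $I$ of outer blocks and a corner $x$, let $D_I(x)$ be the probability that $x$ stays in its piece when the bits in $I$ are resampled. It depends on the types and bits that define $x$. Write $\E^*$ and $\Pr^*$ for conditioning on $x$ being a corner. Summing over pieces and subcubes gives
\[
\E^*[1/D_I]\le S^{\kappa+1}/\gamma,\qquad \E^*[D_I/D_J]\le1\quad(J\subseteq I).
\]
Hence $\E^*[-\log D_I]$ lies between $0$ and $O(\lambda^{1.4})$. It depends only on $|I|$ and is nondecreasing.

Among the $\Omega(\lambda/\log\lambda)$ numbers $s=Z^\ell N^{100}\lambda^{21i}\le N^{102}$, choose one for which this quantity grows by $O(\lambda^{0.4}\log\lambda)=o(\Delta)$ from $s$ to $\lambda^{21}s$. Fix $I$ of size $\lambda^{21}s$. For $J\subseteq I$ of size $s$, the negative part of $\log(D_J/D_I)$ has mean at most $1$. Markov's inequality gives
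\begin{equation}\label{light}
\Pr\nolimits^*[D_J\le2^{\Delta/2}D_I]=1-o(1).
\end{equation}

Choose $d$ disjoint \emph{bundles} of blocks in $I$, arranged in $\ell$ \emph{levels}. Level $j$ has $m$ bundles of size $s_j=s/Z^{j-1}\ge N^{100}$. A \emph{cube} consists of random types, two independent settings of the bits of each bundle, and one setting of all other bits. Selecting one setting per bundle defines an affine map $\Phi:\R^d\to\R^n$. A uniform vertex of $\{0,1\}^d$ is mapped to a point distributed as $x$. The edge vectors of the cube are independent, with law $W_{s_j}$ on level $j$. Let $\mu$ be the uniform measure on vertices.

Call $A\subseteq\{0,1\}^d$ \emph{even} if $\mu(A)\ge2^{-\lambda^2-2}$ and every $\zeta\in A$ has the following property. For at least half of the $\lambda^3$-subsets $R$ of level $1$, the density of $A$ in the face through $\zeta$ with free coordinates $R$ is at most $2^\Delta\mu(A)$. We say that such an $R$ \emph{suits} $\zeta$.

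\begin{lemma}\label{even}
With probability at least $\gamma/4$, the cube has even sets of total measure at least $\gamma/4$ that are mapped into distinct pieces.
\end{lemma}
\begin{proof}
Call a bundle $J$ of level $1$ \emph{light} for $x$ if the event in (\ref{light}) holds. Call a corner \emph{regular} if $D_I\ge2^{-\lambda^2}$ and at least half of level $1$ is light for it. This has $\Pr^*$-probability $1-o(1)$.

Choose $R$ at random, switch a uniform subset $R'\subseteq R$, and call the new point $x'$. If $x'$ is in the piece of $x$, it has the same value $D_I$. For $J\in R'$, condition on everything except the new setting of $J$. The probability that $x'$ is in that piece and $J$ is light for it is then at most $2^{\Delta/2}D_I$. Without conditioning, $x'$ is independent of $R'$. So the probability that $x'$ is regular and no member of $R'$ is light for it is $2^{-\Omega(\lambda^3)}$.

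Consider the density of regular points of the piece of $x$ in the face given by $R$, divided by $D_I$. On regular $x$ its $\E^*$-mean is at most $\lambda^32^{\Delta/2}+o(1)$. So, with $\Pr^*$-probability $1-o(1)$, $x$ is regular and this ratio is at most $2^{\Delta-2}$ for half of the sets $R$.

For each piece, let $A$ consist of the vertices with this property. Discard $A$ if $\mu(A)<D_I/4$. The densities $D_I$ of all pieces sum in expectation to the probability of a corner, so we discard at most a quarter of that probability. The remaining sets are even, and their expected total measure is at least $\gamma/2$.
\end{proof}

We call the cubes of Lemma \ref{even} \emph{useful}.

\subsubsection{Averages of corners}

Let $q$ be the power of two in $[\lambda^{55},2\lambda^{55})$. Let $\nu_1$ be the law of the sum of two independent uniform elements of $\{0,\dots,q-1\}$, and let $\nu=\nu_1^{\otimes d}$.

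\begin{lemma}\label{sum}
If $A$ is even, then $\nu\big(\Z^d\cap(2q-2)\operatorname{conv}A\big)\ge\gamma\mu(A)$.
\end{lemma}
\begin{proof}
Start with $B=A$ and the measure $\mu$. For $c=1,2,2,4,4,\dots,q/2,q/2$ in turn, replace $B$ by $B+\{c\zeta:\zeta\in A\}$. At the same time replace the measure, the law of $Y$ say, by the law of $V=Y+cX$, where $X$ is an independent uniform vertex. The final measure is $\nu$. There are $O(\log\lambda)$ steps, so it suffices to show that a step loses at most a factor $2^{\Delta+3}$ when $\Pr[Y\in B]\ge2^{-\lambda^3}$.

Let $\beta$ be the law of one coordinate of $Y$. Then $\sum_v\min(\beta(v),\beta(v-c))\ge1/4$. Indeed, $\beta$ is either triangular on $\{0,\dots,2c-2\}$ with $c$ even, or has the uniform law on $\{0,\dots,2c-1\}$ as a convolution factor. Mark each coordinate $i$ independently with probability
\[
\min(\beta(V_i),\beta(V_i-c))/\beta(Y_i).
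\]
The marks are independent of $X$ and have a common probability at least $1/4$. Given $V$, the marks and the unmarked part of $X$, the marked part of $X$ is uniform.

Choose a uniform $\lambda^3$-subset $R$ of the marked part of level $1$, if there is one. Consider the event that $Y\in B$, $X\in A$ and $R$ suits $X$. Conditioning on $V$, the marks, $R$ and the part of $X$ outside $R$ bounds its probability by
\[
\Pr[V\in B+cA]\cdot2^\Delta\mu(A).
\]
For a lower bound, fix $X\in A$. Except with probability $e^{-\Omega(m)}$, at least $m/8$ coordinates of level $1$ are marked. Given their number, the fraction of their $\lambda^3$-subsets that suit $X$ has mean at least $1/2$. Exchanging one marked coordinate changes it by at most $8\lambda^3/m$. By Azuma's inequality, it is below $1/4$ with probability $\exp(-\Omega(\lambda^{14}))$. So our event has probability at least $\mu(A)\Pr[Y\in B]/8$.
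\end{proof}

Let $\omega$ be the product weight on $\Z^d$ whose factor is $\nu_1(v)+1/(qd)$ for $0\le v\le3q$ and zero elsewhere. Its total mass is at most $e^4$. Within this range, a unit step changes a factor by a relative amount at most $d/q$. Hence
\begin{equation}\label{smooth}
\omega(y+v)\ge\nu(y)/2\qquad\text{for }v\in\{0,\dots,\lambda^{12}\}^d.
\end{equation}
For a cell $K$, put $\widehat K=\Z^d\cap(2q-2+\lambda^{12})\Phi^{-1}(K)$. Let $\mu_K$ be the total measure of the even sets mapped into $K$. The sets $\widehat K$ are disjoint. So in each useful cube we can fix a cell $K$ with
\begin{equation}\label{cell}
\mu_K\ge\frac\gamma{300}\Big(\omega(\widehat K)+\frac1S\Big).
\end{equation}
Give each flag of its leaf the \emph{mass} $\mu(A)$ of the corresponding even set, or zero if there is none.

\subsubsection{Ladders}

For $v\in\R^d$ write $b(v)=b\cdot(\Phi(v)-\Phi(0))$. A \emph{ladder} is a sequence $T_1,\dots,T_\ell$, where each $T_j$ is a list of at most $\lambda^5$ differences of vertices in $\Phi^{-1}(K)$. Put $\|b\|_j=\max_{v\in T_j}|b(v)|$. The ladder \emph{resolves} a flag if some term of the flag, with vector $b$ and scale $\sigma$, satisfies
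\[
\|b\|_j\ge\lambda^{12}\|b\|_{j+1}\quad(j<\ell),\qquad\|b\|_\ell\ge\lambda^{60}\sigma.
\]

\begin{lemma}\label{noladder}
In a useful cube, no ladder resolves flags of total mass at least $\mu_K/2$.
\end{lemma}
\begin{proof}
Suppose one does. Let $B$ be the union of the sets from Lemma \ref{sum} for the resolved flags. These sets are disjoint because the pieces are disjoint and convex. So $\nu(B)\ge\gamma\mu_K/2$.

Write each entry $v$ of the ladder as $\zeta_v-\zeta'_v$. For $y\in B$ and coefficients $c_v\in\{0,\dots,\lambda^6\}$, form
\[
y+\sum_v\big(c_v\zeta_v+(\lambda^6-c_v)\zeta'_v\big).
\]
Add copies of a fixed vertex of $\Phi^{-1}(K)$ until exactly $\lambda^{12}$ vertices have been added. By convexity the result lies in $\widehat K$. We bound the number of pairs $(y,c)$ with a given result.

For $y\in B$, fix a resolving term $(b,t,\sigma)$ of its flag, and vectors $v_j\in T_j$ attaining $\|b\|_j$. There are at most $\lambda^{5\ell}$ possible sequences $(v_j)$. Fix this sequence and the coefficients of all other entries, and write $c_j$ for $c_{v_j}$. For a suitable sign, the affine function
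\[
y'\longmapsto\pm\big(b\cdot\Phi(y'/(2q-2))-t\big)
\]
is nonnegative on $B$ and is at most $2\kappa\sigma$ at $y$.

Let $(y',c')$ give the same result, and let $j$ be the first index with $c'_j\ne c_j$. Then $y'-y=\sum_{i\ge j}(c_i-c'_i)v_i$. The first term dominates under $b$, and $|b(y'-y)|\ge\|b\|_j/2>4q\kappa\sigma$. So the function must increase from $y$ to $y'$. This determines the sign of $c_j-c'_j$ from $y$ and $j$ alone. Among the pairs that share $c_1,\dots,c_{j-1}$, each therefore has the largest or the smallest value of $c_j$. This leaves at most $2^\ell$ pairs.

Thus a given result arises from at most a $(2/\lambda)^\ell\le2^{-\ell}$ fraction of the coefficient vectors. By (\ref{smooth}),
\[
\omega(\widehat K)\ge2^{\ell-1}\nu(B)\ge2^{\ell-2}\gamma\mu_K.
\]
This contradicts (\ref{cell}), since $2^\ell\gamma^2\to\infty$.
\end{proof}

\begin{lemma}\label{ladder}
In some useful cube, a ladder resolves flags of total mass at least $\mu_K/2$.
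\end{lemma}
\begin{proof}
\emph{Sampling the flags.} Divide the coordinates into $\lambda^{16}$ \emph{columns}, each with $\lambda^4$ bundles on every level. A column has at most $\lambda^5$ coordinates. At most $2^{\lambda^{11}}$ ladders have all their entries supported in a single column.

In a useful cube, sample $\lambda^{12}$ flags in proportion to mass. By a union bound, some sample has the property that every such ladder resolving all its members resolves half of the mass. There are at most $2^{\lambda^{14}}$ possible samples. So one list $\mathcal F$ of flags has this property for a set of useful cubes of probability at least $2^{-\lambda^{15}}$. Fix $\mathcal F$. It involves at most $\lambda^{13}$ query vectors.

\emph{Choosing a column.} Put $r=\lceil30\lambda^{0.7}\rceil$. A \emph{test} is a linear map $\Psi$ of one of two kinds. It consists either of $r$ query vectors from $\mathcal F$, each divided by a power of two between $1$ and $2^{2n^2}$, or of the vectors $b_i/(\lambda^{65}\sigma_i)$ of a flag in $\mathcal F$. There are $2^{O(\lambda^{1.7})}$ tests. We claim that a column of a random cube has the following two properties with probability at least $1/2$.
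\begin{enumerate}
\item[(i)] For each of its edge vectors $v$, on level $j$ say, and each real combination $b$ of the query vectors of $\mathcal F$,
\[
\Pr\big[|b\cdot W_{s_j}|\ge\lambda^{-13}|b\cdot v|\big]\ge\lambda^{-21}.
\]
\item[(ii)] Let $\Psi$ be a test with $Q(\Psi W_{s_j})\le S^{-9}$. In a face whose free coordinates are level $j$ of the column, every set of vertices of density at least $S^{-4}$ has diameter above $1$ under $\Psi\Phi$, in the maximum norm.
\end{enumerate}
For (i), map $v$ and $\lambda^{20}$ independent copies of it by the query vectors. By Lemma \ref{volume}(a) and symmetry, the image of $v$ is a combination of at most $\lambda^{13}$ of the other images with coefficients in $[-1,1]$, except with probability $\lambda^{-7}$. So, except with probability $2\lambda^{-7}$ over $v$, this has conditional probability at least $1/2$. That implies (i) for $v$. Take a union bound over the column.

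For (ii), split level $j$ of the column into $\lambda^2$ parts of size $\lambda^2$. Two uniform vertices of one part have images within distance $1$ with expected probability at most $2^{-\lambda^2}+S^{-9}$. So with probability at least $1/2$ the actual probability is below $S^{-8}$. One such part implies (ii), by passing to a densest fibre along it. All parts fail with probability at most $2^{-\lambda^2}$. Take a union bound over tests and levels.

The columns are independent, and $2^{-\lambda^{16}}<2^{-\lambda^{15}}$. Hence one of the useful cubes served by $\mathcal F$ has a column satisfying (i) and (ii). It remains to build a ladder in this column that resolves all of $\mathcal F$.

\emph{Shrinking the diameters.} We construct sets $X_1\supseteq\dots\supseteq X_\ell$ of vertices in $\Phi^{-1}(K)$. The set $X_j$ will have density at least $S^{-3}$ in a face whose free coordinates are levels $j,\dots,\ell$ of the column. By (\ref{cell}), we can choose $X_1$ of density at least $S^{-2}$.

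Given $X_j$ with $j<\ell$, fix level $j$ so that the density does not decrease, obtaining $X'$. Divide each query vector of $\mathcal F$ by its diameter on $X_j$, rounded up to a power of two. Omit those of diameter zero. Form the matrix of values of these vectors on $X'-X'$, and apply Lemma \ref{volume}(b) with $\varepsilon=\lambda^{-18}$. The order of the resulting submatrix is at most the dimension $\lambda^5$. We claim that it is less than $r$.

Otherwise, $r$ of its rows give a test $\Psi$. Let $\theta\in\R^r$ be a unit vector. The bound on the inverse gives a difference on which $\theta\cdot\Psi$ has absolute value at least $\lambda^{-26}$. So some edge vector $v$ of a level beyond $j$ has $|\theta\cdot\Psi v|\ge\lambda^{-31}$. Apply (i). Adding an independent symmetric variable at most halves a two-sided tail probability, so
\[
\Pr\big[|\theta\cdot\Psi W_{s_{j+1}}|\ge\lambda^{-44}\big]\ge\lambda^{-21}/2.
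\]
Consequently, with high probability, $\lambda^{23}$ copies of $\Psi W_{s_{j+1}}$ contain $r$ vectors, each at distance at least $\lambda^{-44}$ from the span of its predecessors. In reverse order they are $(\lambda^{-44},0)$-triangular. Since $W_{s_j}$ is a sum of $Z$ copies of $W_{s_{j+1}}$, Lemma \ref{fourier} gives
\[
Q(\Psi W_{s_j})\le Z^{-r/3}\le S^{-9}.
\]
But $X_j$ has diameter at most $1$ under $\Psi\Phi$. Its densest fibre along level $j$ contradicts (ii). The claim follows.

Cut the range of each selected row on $X'$ into intervals of length $\varepsilon$, and let $X_{j+1}$ be a largest resulting class. Every row varies by at most $r\varepsilon$ on this class. So the diameter of every query vector of $\mathcal F$ decreases by a factor at least $\lambda^{17}$. The total loss of density over all steps is $\lambda^{O(r\ell)}=2^{O(\lambda^{1.15}\log\lambda)}\le S$, as required.

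Finally, let $\Psi$ be the test of a flag in $\mathcal F$. By Lemma \ref{spread},
\[
Q(\Psi W_{s_\ell})\le\lambda^{65\kappa}N^{-\kappa/2}\le S^{-9}.
\]
By (ii), some term of the flag has diameter above $\lambda^{65}\sigma$ on $X_\ell$. Choose $T_j\subseteq X_j-X_j$ by Lemma \ref{volume}(a). For every $b$, the number $\|b\|_j$ is at most the diameter of $b$ on $X_j$ and at least $\lambda^{-5}$ times it. This ladder resolves every flag of $\mathcal F$.
\end{proof}

Lemmas \ref{noladder} and \ref{ladder} contradict each other. This proves Theorem \ref{few}.

\subsection{The main result}

\begin{theorem}\label{equations}
For every prime $p$, Stabbing Planes refutations of the system \emph{(\ref{system})} have length $\exp(\Omega(\log^{6/5}n))$.
\end{theorem}
\begin{proof}
By Theorems \ref{many} and \ref{few}, there is no rounding tree with at most $2^{\lambda^{1.2}}$ nodes. Apply Lemma \ref{tree} and $\lambda=\Theta(\log n)$.
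\end{proof}

For $p=2$, the coordinates $x_{f,1}$ of a point of $P$ satisfy the clauses of the usual Tseitin formula of $G$. So the bound holds for that formula too.

\begin{theorem}[The main result]\label{main}
For a finite idempotent algebra $\mathbb A$, the following are equivalent.
\begin{enumerate}
\item $\mathbb A$ has bounded width.
\item For every finite language invariant under $\mathbb A$, the negative instances have Resolution refutations of polynomial length.
\item The same holds for Cutting Planes.
\item The same holds for Stabbing Planes.
\end{enumerate}
If these conditions fail, then two ternary relations invariant under $\mathbb A$ have negative instances with $n$ atoms, for infinitely many $n$, that require Stabbing Planes length $\exp(\Omega(\log^{6/5}n))$.
\end{theorem}
\begin{proof}
The implications $1\Rightarrow2\Rightarrow3\Rightarrow4$ are in \cite{AO}, \cite{CCT} and \cite{SP}, respectively.

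Suppose that $\mathbb A$ does not have bounded width. Let $h$ be the homomorphism of Theorem \ref{algebra}, defined on a subalgebra $B$. Choose an element $g$ of prime order $p$ in its image. The operations of the image are additive and idempotent. Hence the relations
\[
R_c=\{(a,a',a'')\in B^3:h(a)+h(a')+h(a'')=cg\},\qquad c=0,1,
\]
are invariant under $\mathbb A$. Impose $R_1$ on the edges at the root of $G$ and $R_0$ at every other vertex. Summing over the two sides shows that this instance is negative.

For each $a\in\Z_p$, choose one preimage of $ag$ and identify it with $a$. Set the atoms of all other values to zero. This embeds $P$ in the polytope of the instance. Every refutation of the instance therefore restricts to a refutation of $P$, and Theorem \ref{equations} applies.
\end{proof}

\begin{remark}
It is necessary to consider all invariant languages rather than a single one. Take the domain $\Z_2^2$ with the binary relations $\alpha(x)=\beta(y)$, for affine functions $\alpha,\beta:\Z_2^2\to\Z_2$. This language encodes linear equations, so it does not have bounded width. But each constraint yields, in constant length, an integer equation between two sums of atoms. In a negative instance, a sum of such equations and of equations $\sum_ax_{e,a}=1$ has even coefficients and an odd right side. One more branching refutes it.
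\end{remark}

\section{Conclusion notes}

At the level of algebras, branch and cut has polynomial refutations in exactly the same cases as Resolution. The linear case of the CSP dichotomy is already beyond its reach, whatever branching directions and coefficients are used.

The exponent $6/5$ is not optimized. For $p=2$ the upper bound has exponent $2$, and we do not close this gap. Our argument also does not determine the Stabbing Planes complexity of tractable problems beyond linear equations. Coset constraints over a nonabelian group are a natural test of whether a tractable problem can require more than quasi-polynomial length.

\end{document}
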